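# Khintchine's theorem for self-conformal measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Khintchine's dichotomy and Schmidt's counting theorem for Gibbs measures of real-analytic conformal iterated function systems on $\mathbb R^d$ whose limit set lies in no analytic hypersurface. No separation, dimension or algebraicity assumption is needed. For $d\ge2$ there are no exceptions. For $d=1$ we exclude only Möbius systems that are virtually conjugate into $\mathrm{PGL}_2(\mathbb Z)$ by a rational or Liouville matrix. These are exactly the systems for which polynomial equidistribution in the space of lattices fails.

## 1. Introduction

For a non-increasing $\psi:\mathbb N\to[0,\infty)$, let $W(\psi)$ be the set of $\xi\in\mathbb R^d$ for which $\|q\xi-p\|_\infty<\psi(q)$ has infinitely many solutions $(p,q)\in\mathbb Z^d\times\mathbb N$. A probability measure $\sigma$ satisfies *Khintchine's dichotomy* if $\sigma(W(\psi))$ is $0$ or $1$ according as $\sum\psi(q)^d$ converges or diverges. Following a question of Mahler, Kleinbock, Lindenstrauss and Weiss [KLW] asked which fractal measures do.

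**Previous results.** After work of Simmons–Weiss [SW] and Khalil–Luethi [KL], Bénard, He and Zhang [BHZ1, BHZ2] proved the dichotomy for irreducible self-similar measures. Shao [Sh] extended it to their $C^{1+\alpha}$ images, and products of self-similar measures are treated in [AG, Z]. These dichotomies all concern systems that are affine in some coordinates.

For nonlinear systems, the known results include extremality and non-sharp convergence criteria [U, PV, DFSU], and results under Fourier-analytic hypotheses [DJ]. For Möbius maps there are qualitative results [SW], and effective equidistribution of random walks with algebraic entries [BH1].

The dichotomy can fail for nonlinear systems. The maps $1/(1+x)$ and $1/(2+x)$ generate the set $E_2$ of continued fractions with digits $1,2$, all of whose points are badly approximable. Shao [Sh, Problem 5.1] asks for the right condition on a repeller. We determine it for analytic conformal repellers that lie in no analytic hypersurface.

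**Setting.** A *conformal system* consists of:

- a finite, strongly connected, aperiodic directed graph;
- a bounded convex open set $\Omega_a\subset\mathbb R^d$ for each vertex $a$;
- for each edge $e$ from $a$ to $b$, a map $\phi_e:\overline\Omega_b\to\Omega_a$, real-analytic near $\overline\Omega_b$, whose derivative at every point is a similarity of ratio in $(0,1)$.

A graph with one vertex gives an ordinary iterated function system. For a path $w=e_1\cdots e_n$ put $\phi_w=\phi_{e_1}\circ\dots\circ\phi_{e_n}$. An infinite path $\omega$ determines a limit point $\pi(\omega)$, and the paths starting at $a$ give a compact set $K_a\subset\Omega_a$. We always assume:

> **(ND)** For every $a$, no nonzero real-analytic function on $\Omega_a$ vanishes on $K_a$.

For $d=1$ this just says that $K_a$ is infinite.

Let $\mathbb P$ be the shift-invariant Gibbs measure of a Hölder potential on infinite paths, and let $\mathbb P_a$ be $\mathbb P$ conditioned on starting at $a$. Fix a vertex $o$ and a map $h:\overline\Omega_o\to\mathbb R^d$, real-analytic with invertible derivative near $\overline\Omega_o$. The measure we study is
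$$\sigma=(h\circ\pi)_*\mathbb P_o .$$
A *loop* is a path from $o$ to $o$.

Let $G=\mathrm{PGL}_{d+1}(\mathbb R)$, acting on $\mathbb R^d$ by projective maps, and let $\Lambda=\mathrm{PGL}_{d+1}(\mathbb Z)$. Then $X=G/\Lambda$ is the space of unimodular lattices, with base point $x_0=\mathbb Z^{d+1}$ and Haar probability measure $\mu_X$. We use a right-invariant Riemannian metric on $G$ and the quotient metric on $X$. Let $g_{t,s}\in G$ be the map $z\mapsto t(z-s)$.

Call $g\in\mathrm{PGL}_2(\mathbb R)$ *Liouville* if for every $R$ there is a nonsingular integer matrix $M$ with $\|M\|\ge2$ and $d(g,M)\le\|M\|^{-R}$. This includes all $g\in\mathrm{PGL}_2(\mathbb Q)$.

**Definition.** The measure $\sigma$ is *exceptional* if the following three conditions hold:

1. $d=1$;
2. $\gamma_w=h\phi_wh^{-1}$ is a Möbius map for every loop $w$;
3. the group $\Gamma$ generated by the $\gamma_w$ has a finite orbit $\Gamma gx_0$ with $g$ Liouville.

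**Theorem A.** *If $\sigma$ is not exceptional, it satisfies Khintchine's dichotomy. In the divergent case, for $\sigma$-almost every $\xi$,*
$$\#\{(p,q):1\le q\le n,\ \|q\xi-p\|_\infty<\psi(q)\}\sim2^d\sum_{q\le n}\psi(q)^d .$$

Write $\|f\|_{\rm Lip}=\|f\|_\infty+\operatorname{Lip}f$.

**Theorem B.** *Suppose $\sigma$ is not exceptional. For every $\eta\in(0,1)$ there is $c>0$ such that, for $t\ge1$ and bounded Lipschitz functions $f$ on $X$ and $\varphi$ on $\mathbb R^d$,*
$$\Big|\int\varphi(\xi)f(g_{t,\xi}x_0)\,d\sigma(\xi)-\sigma(\varphi)\mu_X(f)\Big|\ll\|f\|_{\rm Lip}\big(t^{-c}\|\varphi\|_\infty+t^{\eta-1}\operatorname{Lip}\varphi\big).$$

**Proposition C.** *If $\sigma$ is exceptional, the conclusion of Theorem B fails, already for $\varphi=1$. If $g$ is rational, every point of $\operatorname{supp}\sigma$ is badly approximable. Khintchine's dichotomy also fails on some irrational Liouville translates of $E_2$.*

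Thus the condition is necessary and sufficient for polynomial equidistribution. For Khintchine's dichotomy, the only question we leave open is which irrational Liouville conjugates satisfy it.

Theorem A applies, for example, to:

- Hausdorff measure on any analytic cookie-cutter Cantor set with a non-Möbius branch;
- the distribution of $x^2$, where $x$ is distributed by Hausdorff measure on $E_2$;
- Hausdorff measure and the measure of maximal entropy on any hyperbolic Julia set in $\mathbb C=\mathbb R^2$ that lies in no line or circle (use a Markov partition for an iterate, and [BE] for (ND)).

**Method.** We follow the scheme of [BH1, BHZ1]: positive dimension, dimension increment, mixing. For a nonlinear system, the steps of the associated walk on $X$ depend on its past through Sullivan's limit geometries. We therefore need positive dimension *conditionally on a long recent past*, and this is false for $E_2$. The main new work, in §§3–5, shows that failure forces many approximate $\Lambda$-equivalences between cylinders, and classifies the systems that have them.

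The increment in §6 adapts the multislicing argument of [BH1, BH2, BHZ2]. In particular, applying a projection theorem to sums of random subspaces is an idea from [BHZ2]. We give a full proof in the form we need.

## 2. Preliminaries

Constants $c,C>0$ may change from line to line. We fix $\theta<1$ sufficiently close to $1$. Write $[w]$ for a cylinder and $\omega|n$ for the prefix of length $n$. We use the standard Gibbs estimate
$$\mathbb P[uvz]\,\mathbb P[v]=e^{O(\theta^{|v|})}\,\mathbb P[uv]\,\mathbb P[vz], \tag{2.1}$$
where $v$ may be a single vertex. In particular, given a prefix ending at $a$, the law of the future is comparable to $\mathbb P_a$.

Translate coordinates so that $0\in K_a$ for all $a$. Let $A[F]\in G$ be the affine Taylor polynomial of a local diffeomorphism $F$ at $0$. Put
$$\hat F=A[F]^{-1}\circ F,\qquad r_w=\|D\phi_w(0)\|,\qquad F_w=h\phi_w,\qquad x_w=A[F_w]^{-1}x_0 .$$
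Then $e^{-O(|w|)}\le r_w\le\theta^{|w|}$.

The $\phi_e$ extend to holomorphic contractions between fixed complex neighbourhoods of the $\overline\Omega_a$. At real points the norms of their derivatives multiply, by conformality. Bounded distortion thus gives $\|D\phi_w\|\asymp r_w$ at real points, and $\|D\phi_w\|\ll r_w$ on the complex neighbourhoods.

Hence the family $\mathcal K$ of all $\hat\phi_w$ and $\hat F_w$ is uniformly bounded on these neighbourhoods, and $(D\hat F)^{-1}$ is uniformly bounded at real points. The family is stable under $\hat F\mapsto\widehat{\hat F\phi_v}$. Taylor's formula and the chain rule give
$$\hat F_{uv}=\hat\phi_v+O(\theta^{|v|})\ \text{ in }C^1,\qquad x_{wz}=A[\hat F_w\phi_z]^{-1}x_w . \tag{2.2}$$
If $F\in\mathcal K\cup\{h\}$, $t\asymp1/r_z$, and $s$ is in the image of $F\phi_z$, then
$$A[F\phi_z]^{-1}=b\,g_{t,s}\quad\text{with $b$ in a fixed compact subset of }G. \tag{2.3}$$

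A projective map $\lambda$ is recovered from its 2-jet at $z$: for a linear form $l$,
$$\lambda(z+v)=\lambda(z)+\frac{D\lambda(z)v}{1+l(v)},\qquad D\lambda(z)^{-1}D^2\lambda(z)(v,v)=-2l(v)v . \tag{2.4}$$

Let $\|P\|$ denote the largest absolute value of a coefficient of a polynomial $P$.

**Lemma 2.1.** *Fix $k$. For $\hat F\in\mathcal K$ defined on $\Omega_a$, and $P\neq0$ of degree at most $k$,*
$$\max_{K_a}|P\circ\hat F|\asymp\|P\|,\qquad\mathbb P_a\big(|P(\hat F(\pi\omega))|\le\epsilon\|P\|\big)\ll\epsilon^c .$$

*Proof.* Every limit of maps in $\mathcal K$ is analytic with derivative $I$ at $0$. So the first claim follows from (ND) and compactness. Consequently there are $L,c_0$ such that $|P\circ\hat F|\ge c_0\|P\|$ on some cylinder of length $L$.

For a path $v$, apply this to $P_v=P\circ A[\hat F\phi_v]$ and $\widehat{\hat F\phi_v}$, noting that $\|P_v\|\gg C^{-|v|}\|P\|$. Given any prefix of length $jL$, with probability at least some $p>0$ the next $L$ edges force $|P\circ\hat F|\gg C^{-jL}\|P\|$. The first $j$ such trials all fail with probability at most $(1-p)^j$. ∎

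Call a probability measure $\varsigma$ on a fixed ball of $\mathbb R^d$ *diffuse* if $\varsigma(|P|\le\epsilon\|P\|)\ll\epsilon^c$ for all $P\neq0$, with fixed constants for each degree. The measure $\sigma$ is diffuse. So is the law of $\hat F(\pi\omega)$ when $\omega$ is the future given any prefix. By induction, the same bound holds for polynomials in several independent diffuse variables.

**Lemma 2.2.** *For $n\ge1$, the injectivity radius satisfies $\mathbb P_o(\operatorname{inj}(x_{\omega|n})\le\epsilon)\ll n\epsilon^c$.*

*Proof.* We use quantitative nondivergence [KT, §9] on the path space. This space is compact and ultrametric, its balls are cylinders, and $\mathbb P_o$ is doubling. The theorem concerns a continuous map $\omega\mapsto g(\omega)\in\mathrm{SL}_{d+1}(\mathbb R)$. Suppose that for each primitive subgroup of $\mathbb Z^{d+1}$, the covolume $f(\omega)$ of its image satisfies, uniformly,

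- $\sup f\gg1$, and
- $\mathbb P_o(f<\epsilon\sup_{[w]}f\mid[w])\ll\epsilon^c$ for all cylinders $[w]$.

Then $g(\omega)\mathbb Z^{d+1}$ has a nonzero vector shorter than $\epsilon$ with probability $O(\epsilon^c)$.

Take $g(\omega)=g_{t,\xi}$ with $\xi=h\pi\omega$ and $t\ge1$. For a multivector $\mathbf w=\mathbf w_1+\mathbf w_2\wedge e_{d+1}$, the coordinates of $g_{t,\xi}\mathbf w$ are affine in $\xi$. So Lemma 2.1 gives the second hypothesis. In degrees $1,\dots,d$, the expanded component is $\mathbf w_1-\mathbf w_2\wedge\xi$, whose coefficient norm is $\asymp\|\mathbf w\|$. This gives the first.

By (2.3), $x_{\omega|n}$ is a bounded translate of $g_{2^j,\xi}x_0$ for some $0\le j\ll n$. The injectivity radius is bounded below by a constant times a fixed power of the length of the shortest vector. Sum over $j$. ∎

## 3. Arithmetic coincidences between cylinders

For large $m$, let $\mathbb P_{m,a}$ be the law of $\omega|m$ under $\mathbb P_o$, conditioned on ending at $a$. In §§3 and 5, let $u,u'\sim\mathbb P_{m,a}$ and $\omega\sim\mathbb P_a$ be independent, and put $y=\pi\omega$. By (2.1) and mixing, the law of $u\omega$ is at most $C\,\mathbb P_o$.

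**Proposition 3.1.** *Suppose $\sigma$ is not exceptional. For every $C_0$ there are $R,c>0$ such that*
$$\Pr\big(\exists\lambda\in\Lambda:\ \|\lambda\|\le e^{C_0m},\ |\lambda F_u(y)-F_{u'}(y)|\le e^{-Rm}\big)\ll e^{-cm}.$$

The proof occupies this section and the next.

### Reduction to jets

Say that $u,u'$ *$R$-collide at $y$* if, for some such $\lambda$, all derivatives of $\lambda F_u-F_{u'}$ of orders $0$ to $4$ at $y$ are at most $e^{-Rm}$. It suffices to find $R,c$ with
$$\Pr(u,u'\ R\text{-collide at }y)\ll e^{-cm}. \tag{3.1}$$

To see this, let $\|f\|_{C^5}\le1$ and write $j^4f$ for its 4-jet. We claim that
$$\Pr\big(|f(y)|\le r^5,\ |j^4f(y)|\ge r^{1/2}\big)\ll r^c .$$
Partition the paths into cylinders $[v]$ with $r_v\asymp r$. If a cylinder contains a point with $|j^4f|\ge r^{1/2}$, let $P$ be the Taylor polynomial of degree 4 there. Then $\|P\circ A[\phi_v]\|\gg r^{9/2}$, while $|f-P|\ll r^5$ on the cylinder. Lemma 2.1 proves the claim.

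Apply the claim to the coordinates of $e^{-Cm}\ell(F_u)(\lambda F_u-F_{u'})$, where $\ell$ is the denominator of $\lambda$. On the event in Proposition 3.1 we have $e^{-O(m)}\le|\ell(F_u(y))|\le e^{O(m)}$. Take $r=e^{-R'm}$ with $R'$ large, and sum over the $e^{O(m)}$ choices of $\lambda$. This gives the reduction.

### Two cocycles

Let $\mathcal N\phi=d\log\|D\phi\|$, a 1-form that we also regard as a vector field. For conformal $\phi$,
$$(D\phi)^{-1}D^2\phi(v,v)=2\,\mathcal N\phi(v)\,v-|v|^2\,\mathcal N\phi . \tag{3.2}$$
For $d=1$, let $\mathcal S\phi$ be the Schwarzian derivative, regarded as a quadratic differential.

Both $J=\mathcal N$ and $J=\mathcal S$ satisfy $J(\phi\circ\chi)=\chi^*J\phi+J\chi$. So along the suffixes $w$ of a left-infinite path $\vartheta$, the $J\phi_w$ converge exponentially fast to an analytic limit $J_\vartheta$. Call $J$ *rigid* if $J_\vartheta$ depends only on the last vertex $a$ of $\vartheta$. In that case we write it $J_a$, and for $u$ from $o$ to $a$,
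$$J\phi_u=J_a-\phi_u^*J_o . \tag{3.3}$$

The next lemma is a version of the familiar non-integrability argument from Dolgopyat's method.

**Lemma 3.2.** *If $J$ is not rigid, then for each $\epsilon>0$ there is $c>0$ with*
$$\Pr\big(|J\phi_u(y)-J\phi_{u'}(y)|\le e^{-\epsilon m}\big)\ll e^{-cm}.$$

*Proof.* By (ND), two limits $J_\vartheta,J_{\vartheta'}$ differ at every point of some cylinder $[p]$. We may extend $p$ to end at any given vertex $b$. Then $J_{\vartheta p}$ and $J_{\vartheta'p}$ differ everywhere on $K_b$. Truncating, we get paths $z_b,z_b'$ of a fixed length $L$ such that $|J\phi_{wz_b}-J\phi_{w'z_b'}|\gg1$ on $K_b$, for all $w,w'$.

Fix $u'$ and $y$, and reveal $u$ from right to left in blocks of length $L$. Suppose the last $j$ blocks start at $b$. The values of $J\phi_u(y)$ compatible with next block $z_b$ are at least $e^{-O(j+1)}$ away from those compatible with $z_b'$. For $j\le cm$, one of these two blocks therefore rules out the event. Each has conditional probability $\gg1$, by (2.1) and mixing. ∎

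We now prove (3.1), taking $R$ large. The following cases are exhaustive.

**Case 1: $\mathcal N$ is rigid.** Fix $u$ and $y$. Split the paths that collide with $u$ at $y$ into $O(m)$ classes according to the dyadic size of $r_{u'}$. Fix $u'$ in one class, and let $u''$ range over that class.

By (3.3), $\mathcal N\phi_{u''}-\mathcal N\phi_{u'}=O(r_{u'})$. By (3.2), the local map $F_{u''}F_{u'}^{-1}$ then has bounded 2-jet at $F_{u'}(y)$, and its derivative has bounded inverse. This jet is within $e^{-m}$ of the jet of an element of $\Lambda$. By (2.4), that element lies in a fixed finite set.

So $F_{u''}(y)$ is within $e^{-m}$ of one of $O(1)$ points. Since $\sigma$ is diffuse and $F_{u''}(K_a)$ has diameter $O(\theta^m)$, the class has probability $O(e^{-cm})$.

**Case 2: $\mathcal N$ is not rigid and $d\ge2$.** By (2.4), the cubic map $v\mapsto v\wedge(DF)^{-1}D^2F(v,v)$ is unchanged when $F$ is replaced by $\lambda F$. For $F=F_u$ and $|v|=1$ it equals $-v\wedge\mathcal N\phi_u+O(r_u)$, by (3.2). As $d\ge2$, a collision gives $|\mathcal N\phi_u(y)-\mathcal N\phi_{u'}(y)|\ll\theta^m$. Apply Lemma 3.2.

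**Case 3: $d=1$ and $\mathcal S$ is not rigid.** Here $\mathcal S(\lambda F_u)=\mathcal SF_u=\mathcal S\phi_u+O(r_u^2)$. Apply Lemma 3.2.

In the remaining cases $d=1$, $\mathcal S$ is rigid and $\mathcal N$ is not. Put $Q=\mathcal Sh-\mathcal S_o$. By (3.3),
$$\mathcal SF_u-\mathcal S_a=(Q\circ\phi_u)\,(\phi_u')^2 . \tag{3.4}$$

**Case 4: $Q\not\equiv0$.** The function $Q$ has finitely many zeros on $K_o$, each of finite order. So outside an event of probability $O(e^{-cm})$, both $|Q(\phi_uy)|$ and $|Q(\phi_{u'}y)|$ exceed $\theta^{m/2}$. A collision then forces the logarithmic derivatives of (3.4) for $u$ and $u'$ to agree at $y$ up to $e^{-m}$. These equal $2\mathcal N\phi_u(y)+O(\theta^{m/2})$ and $2\mathcal N\phi_{u'}(y)+O(\theta^{m/2})$. Apply Lemma 3.2.

**Case 5: $Q\equiv0$.** For every loop $w$ we have $\mathcal S(h\phi_w)=\mathcal Sh$, so $\gamma_w=h\phi_wh^{-1}$ is Möbius.

The group $\Gamma$ is Zariski dense. Otherwise the $\gamma_w$ would have a common fixed point. It would lie outside $h(\overline\Omega_o)$, because each nonempty loop has exactly one fixed point there, and these points are dense in $h(K_o)$. Sending it to infinity gives a coordinate $k$ on $\Omega_o$ in which every loop is affine. Then $\mathcal N_\vartheta=\mathcal Nk$ for all $\vartheta$ ending at $o$. By the cocycle identity and analyticity, $\mathcal N$ would be rigid.

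Fix a path $p$ from $a$ to $o$. By analytic continuation, $F_{u'}F_u^{-1}=\gamma_{u'p}\gamma_{up}^{-1}$. So by (2.4) an $R$-collision gives
$$d(\gamma_{up}^{-1}x_0,\gamma_{u'p}^{-1}x_0)\le e^{-Rm+O(m)}.$$
If (3.1) fails for all $R$ and $c$, then fixing suitable $u$ and $y$ yields the hypothesis of the next proposition. That proposition therefore completes the proof.

## 4. Möbius systems

**Proposition 4.1.** *Let $d=1$, let all $\gamma_w$ be Möbius, and let $\Gamma$ be Zariski dense. Suppose that along a sequence $m\to\infty$ there are sets $\mathcal W$ of loops of length $m$ with*
$$\mathbb P[\mathcal W]\ge e^{-o(m)},\qquad\operatorname{diam}\{\gamma_w^{-1}x_0:w\in\mathcal W\}\le e^{-R_mm},\qquad R_m\to\infty .$$
*Then $\sigma$ is exceptional.*

*Proof.* We work along the sequence. *Moderate* means of size $e^{O(m)}$. For rational numbers and matrices it refers to the height. The symbol $\approx$ means that the distance is at most $e^{-R_m'm}$, for a sequence $R_m'\to\infty$ independent of the indices involved. Moderate rational objects related by $\approx$ are equal for large $m$. We also use the following fact.

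> $(*)$ Let $g\in G$ be moderate. Suppose conjugation by $g$ takes a moderate rational basis of $M_2(\mathbb R)$ to matrices that are $\approx$ moderate rational ones. Then $g$ is $\approx$ a moderate element of $\mathrm{PGL}_2(\mathbb Q)$.

Indeed, the entries $\pm g_{ij}g_{kl}/\det g$ of the conjugation map are $\approx$ moderate rationals. Hence so are the ratios of the entries of $g$ to its largest entry.

Let $\Gamma_0$ be generated by the $\gamma_{s'}\gamma_s^{-1}$, where $s,s'$ are loops of equal length. It contains the commutators of the $\gamma_z$, and $\gamma_z\Gamma_0\gamma_z^{-1}\subset\Gamma_0$ for every loop $z$. Its Zariski closure is thus nontrivial and normal, so $\Gamma_0$ is Zariski dense.

**Step 1: an almost invariant set.** Let $\mathbb P^{\mathcal W}$ be the law of $\omega|m$ under $\mathbb P$, conditioned on $\mathcal W$. Its relative entropy with respect to $\mathbb P$ is $o(m)$. Fix a large $L$ and a loop $p$, and cut paths into blocks of length $L+2|p|$. For a given block position write $w=w^-vw^+$, where $v$ is the block.

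Apply the chain rule for relative entropy from left to right and from right to left, and then Pinsker's inequality. For all but $o(m)$ positions, the laws of $(w^-,v)$ and $(v,w^+)$ under $\mathbb P^{\mathcal W}$ are within $o(1)$ in total variation of
$$\mathbb P^{\mathcal W}(w^-)\,\mathbb P(v\mid w^-)\quad\text{and}\quad\mathbb P^{\mathcal W}(w^+)\,\mathbb P(v\mid w^+).$$
Choose such a position whose predecessor is also one. Then $w^-$ ends at $o$ with probability $\gg1$. Hence $\mathbb P^{\mathcal W}(v=psp)\gg1$ for every loop $s$ of length $L$. By (2.1), the conditional laws of $w^-$ and of $w^+$ given $v=psp$ are each independent of $s$, up to $O(\theta^{|p|})+o(1)$.

Now let $L$ and $|p|$ tend to infinity sufficiently slowly. Couple the laws conditioned on $v=psp$ and on $v=ps'p$ so that the two suffixes $w^+$ agree with probability $1-o(1)$. Let $x,x'$ be the two values of $\gamma_{w^-p}^{-1}x_0$. When the suffixes agree, the hypothesis gives $x'\approx\gamma_{s'}\gamma_s^{-1}x$. The laws of $x$ and $x'$ are both within $o(1)$ of a law independent of $s,s'$. Appending a common loop to $s$ and $s'$ does not change $\gamma_{s'}\gamma_s^{-1}$, so every fixed generator of $\Gamma_0$ is covered.

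Approximate this law and these couplings using rational weights. We obtain a finite set $Y$ and points $x_i=g_ix_0$ for $i\in Y$, where the $g_i\in\Gamma$ are moderate and take $e^{O(m)}$ values. For each fixed $\gamma\in\Gamma_0$ we also obtain a permutation $\bar\gamma$ of $Y$ with
$$x_{\bar\gamma i}\approx\gamma x_i\quad\text{for all but }o(|Y|)\text{ indices }i. \tag{4.1}$$

**Step 2: rationality.** Choose free generators $\beta_1,\beta_2,\beta_3\in\Gamma_0$ of a Schottky subgroup of $\mathrm{PSL}_2(\mathbb R)$. On $Y^2$, draw an edge labelled $\beta_k$ from $(i,j)$ to $(\bar\beta_ki,\bar\beta_kj)$ whenever (4.1) holds for $\beta_k$ at both $i$ and $j$. This graph has degrees at most 6, and it has $(3-o(1))|Y|^2$ edges.

Repeatedly delete vertices of degree at most 2. If a fraction $\tau$ is deleted, then $3-o(1)\le2\tau+3(1-\tau)$. So $\tau=o(1)$.

From a surviving vertex $(i,j)$ one can follow at least $2^n$ reduced words of length $n$. Take $n=Cm$ with $C$ a large integer. By pigeonholing the pair of lattices at the endpoint, more than $4n+1$ words $\beta$ of length at most $2n$ satisfy $\beta x_i\approx x_i$ and $\beta x_j\approx x_j$. They do not lie in a cyclic group, so two of them, $\beta$ and $\beta'$, do not commute.

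Lift them to $\mathrm{SL}_2(\mathbb R)$. The four vectors $1,\beta,\beta',\beta\beta'\in M_2(\mathbb R)$ have determinant $\pm(\operatorname{tr}[\beta,\beta']-2)$. In a Schottky group this is bounded away from $0$. Conjugating this basis by $g_i^{-1}$, or by $g_j^{-1}$, gives a basis that is $\approx$ a moderate integral one. So $(*)$ applies to $g_j^{-1}g_i$.

Hence there is $g=g_j$ such that, for all but $o(|Y|)$ indices $i$, we have $g^{-1}g_i\approx M_i$ with $M_i\in\mathrm{PGL}_2(\mathbb Q)$ moderate. By (4.1), for each fixed $\gamma\in\Gamma_0$ there is a moderate $\gamma^{\mathbb Q}\in\mathrm{PGL}_2(\mathbb Q)$ with $g^{-1}\gamma g\approx\gamma^{\mathbb Q}$. The relations now become exact:
$$\gamma^{\mathbb Q}M_i\Lambda=M_{\bar\gamma i}\Lambda\quad\text{for all but }o(|Y|)\text{ indices }i. \tag{4.2}$$

**Step 3: integrality.** Let $\Delta\subset\mathrm{SL}_2(\mathbb R)$ be the second derived subgroup of the preimage of $\Gamma_0$ in $\mathrm{GL}_2(\mathbb R)$. We show that all traces in $\Delta$ are integers. Write $\delta\in\Delta$ as $\mathsf w(\gamma_1,\dots,\gamma_k)$, with $\gamma_l\in\Gamma_0$ and $\mathsf w$ in the second derived subgroup of a free group.

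For a prime $\ell$, project the $M_i$ to the Bruhat–Tits tree of $\mathrm{PGL}_2(\mathbb Q_\ell)$. This gives a finitely supported probability measure on the vertices. By (4.2), each $\gamma_l^{\mathbb Q}$ moves it by $o(1)$ in total variation, uniformly in $\ell$.

For $\frac12\le\tau<\frac23$, let $V_\tau$ be the set of vertices all of whose complementary components have mass at most $\tau$. This set is nonempty and convex. The branch at a vertex of $V_\tau$ that contains a neighbour in $V_\tau$ has mass at least $1-\tau>\frac13$. So there are at most two such neighbours, and $V_\tau$ is a path. Moreover $(\gamma_l^{\mathbb Q})^{\pm1}V_\tau\subset V_{\tau+o(1)}$.

Embed $V_{0.65}$ isometrically in $\mathbb R$. On $V_{0.6}$, each $\gamma_l^{\mathbb Q}$ agrees with an isometry of $\mathbb R$. For large $m$, a vertex of $V_{1/2}$ stays in $V_{0.6}$ while the letters of $\mathsf w$ are applied to it. Since $\operatorname{Isom}(\mathbb R)$ is metabelian, this vertex is fixed by $\mathsf w(\gamma_1^{\mathbb Q},\dots,\gamma_k^{\mathbb Q})\in\mathrm{SL}_2(\mathbb Q)$.

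This holds for every $\ell$, so that matrix has integer trace. It is $\approx g^{-1}\delta g$. Letting $m\to\infty$ gives $\operatorname{tr}\delta\in\mathbb Z$.

**Step 4: conclusion.** The group $\Delta$ is Zariski dense, so it contains a basis $\delta_1,\dots,\delta_4$ of $M_2(\mathbb R)$. The ring $\mathcal O=\mathbb Z[\Delta]$ lies in the lattice dual to this basis under the trace form. Hence $\mathcal O$ is a lattice. Each $\gamma_z$ conjugates $\mathcal O$ into itself and preserves volume, so $\Gamma$ normalises $\mathcal O$.

The elements $g^{-1}\delta_kg\in\mathcal O$ form a moderate basis of $\mathbb Q\mathcal O$, and they are $\approx$ moderate rational matrices. Expressing the $\delta_k$ in this basis shows that they too are $\approx$ moderate rational matrices. These matrices obey the rational multiplication table of the $\delta_k$ approximately, hence exactly. Thus $\mathbb Q\mathcal O\cong M_2(\mathbb Q)$. By Skolem–Noether, $\mathbb Q\mathcal O=g_*M_2(\mathbb Q)g_*^{-1}$ for a fixed $g_*\in G$. By $(*)$, $g_*$ is Liouville.

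Finally, $g_*M_2(\mathbb Z)g_*^{-1}$ is commensurable with $\mathcal O$, so it has finitely many $\Gamma$-conjugates. Its normaliser is $g_*\Lambda g_*^{-1}$. Hence $\Gamma g_*x_0$ is finite. ∎

## 5. Positive conditional dimension

Assume that $\sigma$ is not exceptional, and put $N=\dim X=d(d+2)$. For a finite measure $\nu$ on $X$, define
$$\operatorname{ex}(\nu,\rho,\alpha)=\inf\big\{(\nu-\nu')(X):\ 0\le\nu'\le\nu,\ \ \nu'(B_\rho(x))\le\rho^{\alpha N}\ \text{for all }x\big\}.$$
For a path $v$ from $a$, let $\nu_v$ be the law of $x_{uv}$ with $u\sim\mathbb P_{m,a}$. Consider the following property.

> **$D(\alpha)$:** There are $C,c>0$ such that, for all $a$, $\rho\le\frac12$, $m\ge C\log\frac1\rho$ and $n\ge Cm$,
> $$\int\operatorname{ex}(\nu_{\omega|n},\rho,\alpha)\,d\mathbb P_a(\omega)\le Cn^C\rho^c .$$

**Proposition 5.1.** *$D(\alpha)$ holds for some $\alpha>0$.*

*Proof.* We may assume that $\rho$ is small and $\theta^m\le\rho$. Put $v_k=\omega|k$ and $d_k=d(x_{uv_k},x_{u'v_k})$. It suffices to show that
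$$\Pr(d_n\le2\rho)\ll n^2\rho^c .$$
Indeed, Markov's inequality then lets us discard the points $x$ with $\nu_{v_n}(B_{2\rho}(x))>\rho^{c/2}$.

By Lemma 2.2 we may assume $\operatorname{inj}(x_{uv_k})\ge\rho^{1/4}$ for all $k\le n$. By (2.2), the $k$-th steps of the two trajectories are bounded and differ by $O(\theta^k)$. So $d_{k+1}+\rho\asymp d_k+\rho$ for $k\ge m$.

Suppose $d_n\le2\rho$. Let $\tau\ge m$ be minimal such that $d_k\le\rho^{1/2}$ for all $k\in[\tau,n]$. For these $k$ write $x_{u'v_k}=\beta_kx_{uv_k}$ with $d(\beta_k,1)=d_k$. Put $\hat F=\hat F_{uv_\tau}$, $\hat F'=\hat F_{u'v_\tau}$ and $v_n=v_\tau z$. The injectivity bound, applied at each step, gives
$$\beta_n=A[\hat F'\phi_z]^{-1}\,\beta_\tau\,A[\hat F\phi_z].$$
Evaluating at $0$ shows that $\beta_\tau\hat F-\hat F'$ is $O(\rho r_z)$ at $\phi_z(0)$. This function has $C^1$ norm $O(\rho^{1/2})$. If $y_\tau$ is the limit point of the path that follows $v_\tau$, we get
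$$|\beta_\tau\hat F(y_\tau)-\hat F'(y_\tau)|\ll\rho^{1/2}\theta^{n-\tau}. \tag{5.1}$$

*Suppose $\tau>m$.* Then $d_\tau\asymp\rho^{1/2}$, and so $n-\tau\gg\log\frac1\rho$. With $s=\hat F(y_\tau)$, (5.1) and (2.2) give $|\beta_\tau(s)-s|\ll\rho^{1/2+c}$. The numerator of $\beta_\tau(s)-s$ is a polynomial in $s$ of degree at most 2 and norm $\asymp d_\tau$. For each fixed $k$, the element $\beta_k$ depends only on $u,u',v_k$, and given these, $\hat F_{uv_k}(y_k)$ is diffuse. So each value of $\tau$ contributes probability $O(\rho^c)$.

*Suppose $\tau=m$.* Then $\lambda=A[F_{u'v_m}]\beta_mA[F_{uv_m}]^{-1}$ fixes $x_0$, so $\lambda\in\Lambda$. We have $\|\lambda\|\le e^{C_0m}$, with $C_0$ depending only on the system and $h$. By (5.1), $|\lambda F_u(y)-F_{u'}(y)|\ll\theta^{n-m}$. If $n\ge Cm$ with $C$ large, Proposition 3.1 bounds the probability by $O(e^{-cm})=O(\rho^c)$. ∎

## 6. Dimension increment

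We use He's form [He, Theorem 1] of Bourgain's projection theorem. Let $N_\delta$ denote the $\delta$-covering number. For subspaces $V,W$ of complementary dimensions, let $d_\angle(V,W)$ be the absolute determinant of an orthonormal basis of $V$ followed by one of $W$.

**Projection theorem.** *Given $0<j<N$, $0<\alpha<1$ and $\kappa>0$, there is $\epsilon_0>0$ such that the following holds for small $\delta$. Let $S$ be a subset of the unit ball of $\mathbb R^N$, and let $V$ be a random $j$-dimensional subspace. Assume $N_\delta(S)\ge\delta^{-\alpha N+\epsilon_0}$. Assume also that for all $r\ge\delta$, all $x$, and all $W$ of dimension $N-j$,*
$$N_\delta(S\cap B_r(x))\le\delta^{-\epsilon_0}r^\kappa N_\delta(S),\qquad\Pr(d_\angle(V,W)\le r)\le\delta^{-\epsilon_0}r^\kappa .$$
*Then, with probability at least $1-\delta^{\epsilon_0}$, every $S'\subset S$ with $N_\delta(S')\ge\delta^{\epsilon_0}N_\delta(S)$ satisfies $N_\delta(\operatorname{proj}_VS')\ge\delta^{-\alpha j-\epsilon_0}$.*

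Write $\mathfrak g=\mathfrak{sl}_{d+1}(\mathbb R)=\mathfrak g_+\oplus\mathfrak g_0\oplus\mathfrak g_-$, where $\operatorname{Ad}(g_{t,0})$ acts by $t,1,t^{-1}$ respectively. Let $q_s(Z)$ be the $\mathfrak g_+$-component of $\operatorname{Ad}(g_{1,s})Z$, and let $p_s(Z)$ be its $(\mathfrak g_+\oplus\mathfrak g_0)$-component. Then $\dim\mathfrak g_\pm=d$, and $q_s(Z)=0$ exactly when $(s,1)$ is an eigenvector of $Z$.

**Lemma 6.1.** *For every $d$-dimensional $W\subset\mathfrak g$, there is a basis of $\mathbb R^{d+1}$ in which no nonzero element of $W$ has zero diagonal.*

*Proof.* Let $\mathcal B$ be the Zariski open set of bases for which the diagonal map $W\to\mathbb R^{d+1}$ has maximal rank. Suppose this rank is less than $d$.

For a basis in $\mathcal B$, pick $Z\in W$ with zero diagonal and some entry $Z_{ij}\ne0$. Conjugation by $1+tE_{ji}$ gives $Z$ the diagonal $tZ_{ij}(e_j-e_i)$. By maximality of the rank, $e_j-e_i$ already lies in the image of the diagonal map.

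So $\mathcal B$ is covered by the Zariski closed subsets $\mathcal B_{ij}$ on which the image contains $e_j-e_i$. As $\mathcal B$ is irreducible, some $\mathcal B_{ij}$ equals $\mathcal B$. By permuting basis vectors, all of them do. Then the rank is $d$, a contradiction. ∎

**Proposition 6.2.** *For $0<\alpha<1$ there are $\epsilon,c>0$ such that the following holds for small dyadic $\delta$. Let $\varsigma$ be diffuse. Let $\nu$ be a measure of mass at most 1 on $\{\operatorname{inj}\ge\delta\}$, with $\nu(B_r(x))\le\delta^{-\epsilon}r^{\alpha N}$ for all $x$ and all $r\in[\delta^4,\delta^2]$. Then*
$$\int\operatorname{ex}(g_{1/\delta,s}\,\nu,\ \delta^3,\ \alpha+\epsilon)\,d\varsigma(s)\ll\delta^c .$$

*Proof.* We choose $\epsilon_1$ much smaller than the $\epsilon_0$ of the projection theorem as applied below, and $\epsilon$ much smaller than $\epsilon_1$. Put $k=d+2$, so that $N=kd$.

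**Linearisation.** Cut $\{\operatorname{inj}\ge\delta\}$ into pieces around a maximal $\delta^2$-separated set $\{x_i\}$. Write the points of the $i$-th piece as $\exp(Z)x_i$ with $|Z|\ll\delta^2$. Placing the pieces far apart by translations, we regard $\nu$ as a measure on $\mathfrak g$.

Let $\mathcal Q_i$ be the grid partition of $\mathfrak g$ of mesh $\delta^i$. Let $\mathcal R_s$ be the pullback under $p_s$ of the grid of mesh $\delta^3$, and $\mathcal T_s$ the pullback under $q_s$ of the grid of mesh $\delta^4$.

The preimage of a $\delta^3$-ball under $g=g_{1/\delta,s}$ has diameter $O(\delta^2)$, so it meets $O(1)$ pieces. Two of its points $Z,Z'$ in one piece differ by $\exp(Y)$, where $|\operatorname{Ad}(g)Y|\ll\delta^3$ and $Y=Z'-Z+O(\delta^4)$. Hence the preimage meets $O(1)$ atoms of $\mathcal P_s=\mathcal Q_2\vee\mathcal R_s\vee\mathcal T_s$.

**Information functions.** For partitions $\mathcal P,\mathcal Q$ define the functions
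$$I(\mathcal P)(Z)=\frac{\log\nu(\mathcal P(Z))}{\log\delta},\qquad I(\mathcal P|\mathcal Q)=I(\mathcal P\vee\mathcal Q)-I(\mathcal Q),\qquad I_i=I(\mathcal Q_i).$$
We write $\gtrsim$ for an inequality that holds up to $O(\epsilon)$, outside a set of measure $O(\delta^c)$ in $Z$ and the random parameters. The hypothesis gives $I_i\gtrsim i\alpha N$ for $i=2,3,4$. It suffices to prove
$$I(\mathcal P_s)\gtrsim3\alpha N+\epsilon_1/k. \tag{6.1}$$

Markov's inequality gives two rules.

1. $I(\mathcal P|\mathcal Q)\gtrsim I(\mathcal P|\mathcal Q\vee\mathcal Q')$, because $\int\delta^{I(\mathcal P|\mathcal Q)-I(\mathcal P|\mathcal Q\vee\mathcal Q')}d\nu\le1$.
2. If each atom of $\mathcal Q$ meets at most $\delta^{-O(\epsilon)}$ atoms of $\mathcal P$, then $I(\mathcal P|\mathcal Q)\lesssim0$, because $\int\delta^{-I(\mathcal P|\mathcal Q)}d\nu\le\delta^{-O(\epsilon)}$.

By the chain rule and these two rules,
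$$I(\mathcal P_s)\gtrsim I_2+I(\mathcal R_s|\mathcal Q_2)+I(\mathcal T_s|\mathcal Q_3). \tag{6.2}$$

**No loss.** Take independent $s_1,\dots,s_k\sim\varsigma$. A matrix with $d+2$ eigenvectors in general position is scalar. So the determinant of $(q_{s_i})_i:\mathfrak g\to\mathfrak g_+^k$ is a nonzero polynomial in the $s_i$. Outside probability $O(\delta^c)$, the inverse of this map has norm at most $\delta^{-\epsilon}$. Therefore
$$\sum_iI(\mathcal T_{s_i}|\mathcal Q_3)\gtrsim I_4-I_3 .$$

By duality under the trace form, $\mathfrak g=\bigoplus_i\ker p_{s_i}$, with projections of norm $O(\delta^{-\epsilon})$. Let $\mathcal U_i$ be the partition according to the $i$-th component at mesh $\delta^3$. The rules give
$$I_3-I_2-I(\mathcal R_{s_i}|\mathcal Q_2)\lesssim I\Big(\mathcal U_i\,\Big|\,\mathcal Q_2\vee\bigvee_{j\ne i}\mathcal U_j\Big)\lesssim I\Big(\mathcal U_i\,\Big|\,\mathcal Q_2\vee\bigvee_{j<i}\mathcal U_j\Big).$$
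The sum over $i$ of the last terms is $\lesssim I_3-I_2$.

If a set of pairs $(s,Z)$ has measure $\tau$, then by Hölder's inequality all $k$ pairs $(s_i,Z)$ lie in it on a set of measure at least $\tau^k$. So the two bounds on sums imply
$$I(\mathcal R_s|\mathcal Q_2)\gtrsim\tfrac{k-1}k(I_3-I_2),\qquad I(\mathcal T_s|\mathcal Q_3)\gtrsim\tfrac1k(I_4-I_3). \tag{6.3}$$
With (6.2), this gives $I(\mathcal P_s)\gtrsim(I_2+dI_3+I_4)/k$. That proves (6.1) outside the set
$$S=\{I_3\le3\alpha N+\epsilon_1,\ I_4\le4\alpha N+\epsilon_1\}.$$

**Gain.** By (6.2) and the first bound in (6.3), it remains to show that $I(\mathcal T_s|\mathcal Q_3)\gtrsim\alpha d+\epsilon_1$ on $S$.

Fix an atom $Q\in\mathcal Q_3$ that meets $S$. Rescale it to unit size, let $\nu_Q$ be the normalised restriction of $\nu$, and replace $S$ by $S\cap Q$. Then $\nu_Q(B_r(x))\le\delta^{-2\epsilon_1}r^{\alpha N}$ for $r\ge\delta$. Also $S$ is a union of $\delta$-cubes, each of mass at least $\delta^{\alpha N+2\epsilon_1}$. Hence
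$$N_\delta(S\cap B_r(x))\ll\delta^{-4\epsilon_1}(r/\delta)^{\alpha N},\qquad N_\delta(S')\gg\nu_Q(S')\,\delta^{-\alpha N+2\epsilon_1}\quad(S'\subset S). \tag{6.4}$$

Let $E_s\subset S$ be the set where $I(\mathcal T_s|\mathcal Q_3)<\alpha d+\epsilon_1$. It meets at most $\delta^{-\alpha d-\epsilon_1}$ atoms of $\mathcal T_s$. Suppose, for a contradiction, that $\int\nu_Q(E_s)\,d\varsigma\ge\delta^{\epsilon_1}$.

Take $\mathbf s=(s_1,\dots,s_{d+1})$ with independent entries, and put $S'=\bigcap_iE_{s_i}$. By Hölder's inequality, with probability at least $\frac12\delta^{(d+1)\epsilon_1}$ we have $\nu_Q(S')\ge\frac12\delta^{(d+1)\epsilon_1}$. The map $q_{\mathbf s}=(q_{s_i})_i$ takes values in a space of dimension $N-d=d(d+1)$, and
$$N_\delta(q_{\mathbf s}S')\le\delta^{-\alpha(N-d)-O(\epsilon_1)}. \tag{6.5}$$

For generic $\mathbf s$, the kernel of $q_{\mathbf s}$ consists of the traceless matrices that are diagonal in the basis $(s_i,1)$. Let $V=(\ker q_{\mathbf s})^\perp$, for the inner product $\operatorname{tr}(YZ^t)$. For a $d$-dimensional $W$, let $P_W(\mathbf s)$ be the determinant formed from the rows of $q_{\mathbf s}$ and an orthonormal basis of $W$.

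By Lemma 6.1 applied to $W^t$, the polynomial $P_W$ is nonzero. By compactness, $\|P_W\|\gg1$ uniformly in $W$. Both $d_\angle(V,W)$ and the least singular value of $q_{\mathbf s}|_V$ are $\gg|P_W(\mathbf s)|$. Since $\varsigma$ is diffuse, we get $\Pr(d_\angle(V,W)\le r)\ll r^\kappa$ for a fixed $\kappa\in(0,\alpha N]$. Likewise, the least singular value is at least $\delta^{O(\epsilon_1)}$ outside probability $\delta^{(d+2)\epsilon_1}$.

By (6.4), the projection theorem applies with $j=N-d$. With positive probability it gives
$$N_\delta(q_{\mathbf s}S')\ge\delta^{-\alpha(N-d)-\epsilon_0+O(\epsilon_1)},$$
which contradicts (6.5). ∎

**Corollary 6.3.** *$D(\alpha)$ holds for all $\alpha<1$.*

*Proof.* Let $\alpha>0$ be the supremum of the exponents below 1 for which $D$ holds, and suppose $\alpha<1$. Take $\epsilon$ from Proposition 6.2, and $\alpha'<\alpha$ with $8N(\alpha-\alpha')<\epsilon$. Given a small $\rho$, choose a dyadic $\delta$ with $\delta^3\asymp\rho$. Let $m\ge C\log\frac1\rho$ and $n\ge Cm$, with $C$ large.

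Fix $j\ll\log\frac1\delta$, and write $\omega=v\omega'$ with $|v|=n-j$. Apply $D(\alpha')$ at the dyadic scales in $[\delta^4,\delta^2]$, together with Lemma 2.2. After removing expected mass $O(n^C\rho^c)$, the measure $\nu_v$ satisfies the hypothesis of Proposition 6.2. Given $v$, the point $s=\hat\phi_v(\pi\omega')$ is diffuse. So
$$\mathbb E\,\operatorname{ex}(g_{1/\delta,s}\nu_v,\delta^3,\alpha+\epsilon)\ll n^C\rho^c .$$

For every $\omega$ there is such a $j$ for which $z=\omega'|j$ has $r_z\asymp\delta$. For this $j$, (2.2) and (2.3) give $x_{uvz}=b_u\,g_{1/\delta,s}\,x_{uv}$. Here the $b_u$ are bounded, and they lie within $O(\theta^{n-j}/\delta)\le\rho$ of one another. Summing over $j$ gives $D(\alpha+\epsilon/2)$, a contradiction. ∎

## 7. Proofs of the main results

### Proof of Theorem B

We may assume that $f$ is real, $\mu_X(f)=0$, $\|f\|_{\rm Lip}\le1$, and $t$ is large. For a fixed compact $\mathcal C\subset G$, a diffuse $\varsigma$ and $T\ge1$, put
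$$\Theta(x)=\sup_{b\in\mathcal C}\Big|\int f(b\,g_{T,s}\,x)\,d\varsigma(s)\Big| .$$
This function is $O(T)$-Lipschitz.

Decay of matrix coefficients, which extends to Lipschitz functions by smoothing [KM], bounds the squared $L^2(\mu_X)$ norm of the integral, for fixed $b$, by
$$C\iint(1+T|s-s'|)^{-c}\,d\varsigma\,d\varsigma\ll T^{-c'} .$$
Discretising $\mathcal C$ at a small negative power of $T$ gives $\|\Theta\|_{L^1}\ll T^{-c_1}$ for a fixed $c_1>0$.

Fix $\alpha<1$ with $(1-\alpha)N<c_1/4$, and put $T=\rho^{-1/2}$. Suppose $\nu'$ has mass at most 1, is supported on $\{\operatorname{inj}\ge\rho\}$, and satisfies $\nu'(B_\rho(x))\le\rho^{\alpha N}$ for all $x$. Averaging over $\rho$-balls gives
$$\int\Theta\,d\nu'\ll T\rho+\rho^{(\alpha-1)N}\|\Theta\|_{L^1}\ll\rho^c. \tag{7.1}$$

Let $\rho=t^{-\tau}$ with $0<\tau\le\eta$, and let $m=\lceil C\log\frac1\rho\rceil$ with $C$ at least the constant in $D(\alpha)$. For $\omega\sim\mathbb P_o$, let $w$ be the shortest prefix with $r_w\le T/t$. Then $|w|\asymp\log t$. If $\tau$ is small enough, we can write $w=uv$ with $|u|=m$, $|v|=n\ge Cm$ and $\theta^n\le\rho$.

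Given $w$, we have $\xi=h\pi\omega=F_w(y)$, where $y$ is the limit point of the remaining path. Moreover
$$g_{t,\xi}x_0=b_w\,g_{T,\hat F_w(y)}\,x_w,\qquad b_w=(t/T)\,DF_w(0),$$
and the linear map $b_w$ lies in a fixed compact set $\mathcal C$.

Replace $\hat F_w$ by $\hat\phi_v$, and replace the law of $y$ given $w$ by its law given $v$. By (2.1) and (2.2), the total error is $O(T\theta^n)$. Therefore
$$\big|\mathbb E[f(g_{t,\xi}x_0)\mid w]\big|\le\Theta_v(x_{uv})+O(\rho^{1/2}),$$
where $\Theta_v$ is formed with a diffuse measure that depends only on $v$.

Sum over the $O(\log t)$ possible values of $n$. By (2.1), $D(\alpha)$, Lemma 2.2 and (7.1),
$$\mathbb E\,\big|\mathbb E[f(g_{t,\xi}x_0)\mid w]\big|\ll(\log t)^C\rho^c\ll t^{-c'} .$$
Finally, $\varphi(\xi)$ varies by $O(t^{\eta-1}\operatorname{Lip}\varphi)$ on each cylinder $[w]$. ∎

### Proof of Theorem A

We use the criterion of [BHZ2, §9, Theorems 9.2 and 9.3], whose convergence part is due to [KL]. It gives the dichotomy and the counting asymptotic for any probability measure $\sigma$ on $\mathbb R^d$ with the following two properties. Here $\|\cdot\|$ is a $C^l$ norm for a fixed $l\ge1$.

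1. For some $c>0$ and all $t\ge1$, $\ |\int f(g_{t,\xi}x_0)\,d\sigma-\mu_X(f)|\ll\|f\|t^{-c}$.
2. For every $\eta'>0$ there is $c>0$ such that, for $t_1\ge1$ and $t_2\ge t_1^{1+\eta'}$,
$$\Big|\int f_1(g_{t_1,\xi}x_0)f_2(g_{t_2,\xi}x_0)\,d\sigma-\mu_X(f_1)\mu_X(f_2)\Big|\ll\|f_1\|\,|\mu_X(f_2)|\,t_1^{-c}+\|f_1\|\|f_2\|\,t_2^{-c}.$$

Their convention differs from ours by $\xi\mapsto-\xi$, which does not affect the conclusions.

Property 1 is Theorem B with $\varphi=1$. For property 2, take $\varphi(\xi)=f_1(g_{t_1,\xi}x_0)$, which has $\operatorname{Lip}\varphi\ll t_1\|f_1\|$. Apply Theorem B at time $t_2$ with $\eta=\eta'/(2+2\eta')$, and estimate $\sigma(\varphi)$ by property 1. ∎

### Proof of Proposition C

Let $\xi\in h(K_o)$ and $t\ge1$. Take a prefix, with contraction ratio $\asymp1/t$, of a path coding $\xi$. Complete it to a loop $w$ by adding boundedly many edges. By (2.4), $g_{t,\xi}\gamma_w=g_{t,\xi}F_wh^{-1}$ lies in a fixed compact subset of $G$. Since $\Gamma gx_0$ is finite, all the lattices $g_{t,\xi}\,gx_0$ lie in one compact set.

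Suppose $d(g,M)\le\|M\|^{-R}$. Since $M^{-1}\mathbb Z^2\subset(\det M)^{-1}\mathbb Z^2$, the unimodular lattice $g_{t,\xi}\,gM^{-1}x_0$ has no nonzero vector shorter than $c\|M\|^{-1}$. The same then holds for $g_{t,\xi}x_0$, with a smaller $c$, whenever $t\le\|M\|^R$.

There is a function $f$, supported on lattices that do have such a vector, with $\|f\|_{\rm Lip}\ll1$ and $\mu_X(f)\gg\|M\|^{-2}$. Taking $t=\|M\|^R$ and letting $R\to\infty$ rules out any polynomial rate.

If $g$ is rational, take $M$ representing $g$. Then the whole trajectory $(g_{t,\xi}x_0)_{t\ge1}$ is bounded, so $\xi$ is badly approximable.

For the last claim, choose powers of two $q_j$ with $q_{j+1}\ge2Q_j^3$, where $Q_j=\exp(q_j^3)$. Put $\zeta=\sum_j1/q_j$, so that $\zeta$ is within $Q_j^{-3}$ of a fraction with denominator $q_j$. For $\xi\in E_2$, large $j$ and $q\le Q_j$,
$$\operatorname{dist}(q(\xi+\zeta),\mathbb Z)\ge q_j^{-1}\operatorname{dist}(qq_j\xi,\mathbb Z)-qQ_j^{-3}\gg\frac1{qq_j^2}.$$
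Let $\psi(q)=1/(qq_j^3)$ for $Q_{j-1}<q\le Q_j$, with $Q_0=0$. Then $\psi$ is non-increasing and $\sum\psi(q)=\infty$, but $W(\psi)$ does not meet $E_2+\zeta$. ∎
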